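\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bP}{{\mathbf P}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sEnd}{{\mathcal E}nd}
\newcommand{\sExt}{{\mathcal E}xt}
\newcommand{\sHom}{{\mathcal H}om}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\tensor}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dd}{\vee\vee}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\length}{length}
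\renewcommand{\tilde}{\widetilde}
\numberwithin{equation}{section}

\begin{document}

\title[Strong semistability on general hypersurfaces]
{Restriction theorems for strongly semistable sheaves on general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14J60, 14G17}

\begin{abstract}
Let $X$ be any smooth projective variety of dimension $\geq 3$ over an
algebraically closed field of characteristic $p>0$. We prove that a strongly
semistable (strongly stable) sheaf of rank $r$ on $X$ remains so on all
hypersurfaces in a dense Zariski open subset of $|\sO_X(d)|$, once $d$ exceeds
a bound depending only on the polarized variety and on $r$. The smooth
hypersurfaces which have to be excluded lie in a closed set whose codimension
tends to infinity with $d$. Moreover, for large $d$, a single open set serves
for all reflexive sheaves of bounded rank and discriminant. The ground field
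may be countable, for example $\overline{\mathbb F}_p$.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the restriction of strongly semistable sheaves to
hypersurfaces.

A torsion free sheaf $E$ on a polarized variety in characteristic $p$ is
\emph{strongly semistable} (\emph{strongly stable}) if all its Frobenius pull
backs $F^{e*}E$ are slope semistable (slope stable). This is an infinite
sequence of open conditions, so a restriction theorem meets two difficulties.
The degree of the hypersurface must be chosen independently of $e$. Even when
this is possible, one only obtains a statement about the \emph{generic}
hypersurface, which is defined over a transcendental extension of the ground
field. Such a statement says nothing about a \emph{general} hypersurface,
{\it i.e.}, about the members of a dense open set, and over
$\overline{\mathbb F}_p$ it does not produce any hypersurface at all.

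The following notation is used throughout.

\begin{notation}\label{n1}
The field $k$ is algebraically closed of characteristic $p>0$, and $X$ is a
smooth projective variety over $k$ of dimension $n\geq 3$, with a very ample
line bundle $\sO_X(1)=\sO_X(H)$. We put $S_d=H^0(X,\sO_X(d))$. The absolute
Frobenius morphism of any scheme is denoted by $F$.
\end{notation}

Our main result removes both difficulties.

\begin{thm}\label{main}
Let $r\geq 1$ and $b,c\geq 0$ be integers. There is an integer $d_0$,
depending only on $(X,H)$, $r$ and $b+c$, with the following property. Let
$d\geq d_0$, and let $\{E_y\}_{y\in B}$ be a flat family of reflexive sheaves
of rank $r$ on $X$, where $B$ is a $k$-scheme of finite type of dimension
$\leq b$. Then there is a closed subset $Z\subset |dH|$ of codimension $>c$
such that, for every smooth $D\in |dH|\setminus Z$ and every $y\in B(k)$,
\begin{enumerate}
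\item if $E_y$ is strongly semistable then $E_y|_D$ is strongly semistable, and
\item if $E_y$ is strongly stable then $E_y|_D$ is strongly stable.
\end{enumerate}
\end{thm}

When $B$ is a point this is a theorem of Flenner type: the restriction to a
general hypersurface is strongly semistable, and the bound on the degree
involves the sheaf only through its rank. When $B$ parametrizes all semistable
reflexive sheaves of given rank and bounded discriminant (up to twist), it is
a theorem of Bogomolov type: one general hypersurface works for all these
sheaves at once (see Corollary~\ref{c1}). It also follows that, over any $k$,
questions about strong semistability can be moved to a smooth complete
intersection surface defined over $k$ (Corollary~\ref{c2}). The set $Z$ cannot
be dropped (Remark~\ref{r1}). We do not treat the restriction from a surface
to a curve (Remark~\ref{r2}).

We recall what was known. Mehta and Ramanathan [MR1], [MR2] proved that
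semistability and stability are preserved on a general hypersurface of large
degree. Flenner [F] gave a bound in terms of the rank in characteristic $0$.
Langer [L1] proved, in any characteristic, a Bogomolov type theorem with a
bound in terms of the discriminant. That bound grows under Frobenius pull
back, and Brenner [Br] showed that $\Omega_{\bP^2}$ fails to be strongly
semistable on certain smooth curves of arbitrarily large degree. Mehta and
Trivedi [MT], whose paper is our starting point, proved that irreducible
homogeneous bundles on $\bP^n$ are semistable on a general hypersurface, and
strongly semistable on the generic hypersurface, of any degree $\geq 2$, if
$p\neq 2,3$. Langer [L2] obtained strong semistability on very general
hypersurfaces of large degree for varieties with $\mu_{\max}(\Omega_X)\leq 0$
(see also [T]). For arbitrary $X$ the degree in [L2] still depends on the
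number of Frobenius pull backs.

Some of our methods have earlier models. That Frobenius instability in
dimension $\geq 2$ is tied to flatness was discovered by Shepherd-Barron [SB]
in rank two, and extended by Langer [L4], for the reductions modulo $p$ of a
complex bundle. Section~3 proves a statement of this kind for a fixed prime.
In Section~5 we use the Grauert--M\"ulich method with relative Frobenius
morphisms, as in [E] and [L2]. Working with subspaces of $S_d$ of small
codimension is an idea taken from Green's proof of the explicit
Noether--Lefschetz theorem [G].

Here is the plan of the paper. Section~2 collects known facts about strongly
semistable sheaves, numerically flat bundles and syzygy bundles.

In Section~3 we show that a destabilizing line subsheaf of an arbitrarily high
Frobenius pull back lies in a subsheaf of nonpositive discriminant, which
already appears after a bounded number of pull backs. This is what reduces
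infinitely many conditions to finitely many.

In Section~4 we prove an extension property for maps from Frobenius pull backs
of syzygy bundles to sheaves of bounded rank. It holds for all the pull backs
simultaneously.

In Section~5 we apply this to a hypersurface which is generic in a subvariety
of $|dH|$ of bounded codimension. We show that strong semistability is
preserved on it, and that subsheaves of the same slope extend to $X$.

Theorem~\ref{main} and its corollaries are proved in Section~6.

\section{Some general facts}

\subsection{Strongly semistable sheaves}
Let $Y$ be a smooth projective variety of dimension $m\geq 2$ over an
algebraically closed field of characteristic $p$, with a very ample divisor
$H$. An open subset is \emph{big} if its complement has codimension $\geq 2$.
For a torsion free sheaf $V$ of rank $s$ we put $\deg V=c_1(V)H^{m-1}$,
$\mu(V)=\deg V/s$ and
$$\Delta(V)=\bigl(2s\,c_2(V^{\dd})-(s-1)c_1(V^{\dd})^2\bigr)H^{m-2}\in\mathbb Z.$$
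Thus $\Delta$ is always computed on the reflexive hull. It is unchanged by
tensoring with a line bundle, and $\Delta(F^*V)=p^2\Delta(V)$.

A reflexive sheaf $V$ is locally free outside a subset of codimension
$\geq 3$. For a smooth divisor $D\subset Y$ the sheaf $V|_D$ is torsion free,
and we write
$$V_D=(V|_D)^{\dd}.$$
As $F$ is flat, it commutes with taking reflexive hulls. We often use two
elementary facts about a semistable reflexive sheaf $V$. A reflexive subsheaf
of slope $\mu(V)$ is saturated. A map to $V$ from a semistable sheaf of slope
$\mu(V)$ is zero if it vanishes along a divisor.

We need the following results.
\begin{enumerate}
\item[(A)] For a torsion free sheaf $V$ and $e\gg 0$, the Harder--Narasimhan
factors of $F^{e*}V$ are strongly semistable ([L1], Theorem~2.7).
\item[(B)] Tensor products, and hence exterior powers, of strongly semistable
sheaves are strongly semistable modulo torsion ([RR], Theorem~3.23; [L1],
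Theorem~6.1).
\item[(C)] If $V$ is strongly semistable then $\Delta(V)\geq 0$ ([L1],
Theorem~3.2).
\item[(D)] Semistable reflexive sheaves with given rank, given numerical class
of $c_1$, and $\Delta$ bounded above, form a bounded family ([L1],
Theorem~4.4).
\end{enumerate}

\subsection{Numerically flat bundles}
A vector bundle is \emph{numerically flat} if it and its dual are nef. We use
two results of Langer.
\begin{enumerate}
\item[(E)] A reflexive sheaf is a numerically flat bundle if and only if it is
strongly semistable and ${\rm ch}_1H^{m-1}={\rm ch}_2H^{m-2}=0$. Kernels and
cokernels of maps between such bundles are numerically flat bundles ([L3],
Theorem~4.1 and Section~5).
\item[(F)] For $d$ larger than a bound depending only on $(Y,H)$, and for every
smooth $D\in|dH|$, the map $\pi_1^S(D)\to\pi_1^S(Y)$ of S-fundamental group
schemes is faithfully flat ([L3], Theorem~10.2). Hence, if $\sA$ is
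numerically flat on $Y$, every numerically flat subbundle of $\sA|_D$ is the
restriction of a numerically flat subbundle of $\sA$ ([DM],
Proposition~2.21).
\end{enumerate}

\begin{lemma}\label{flat}
\begin{enumerate}
\item Let $V$ be reflexive and strongly semistable with $\Delta(V)\leq 0$.
Then $\sEnd(V)$ is numerically flat, and $V_D$ is semistable for every smooth
irreducible divisor $D\subset Y$.
\item A saturated subsheaf of degree $0$ of a numerically flat bundle is a
numerically flat subbundle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (B) and (C), the reflexive sheaf $\sEnd(V)$ is strongly semistable with
$c_1=0$ and ${\rm ch}_2H^{m-2}=-\Delta(V)=0$. So (E) applies. If
$M\subset V_D$ is saturated with quotient $Q$, then on a big open subset of
$D$ the sheaf $\sHom(M,Q)$ is a quotient of the nef bundle $\sEnd(V)|_D$.
Hence $\mu(M)\leq\mu(Q)$.

(2) The subsheaf and the quotient are strongly semistable of degree $0$. By
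(C) and the Hodge index theorem, both have ${\rm ch}_2H^{m-2}\leq 0$. These
two numbers add up to $0$, so both vanish, and (E) applies to the subsheaf.
\end{proof}

\subsection{Syzygy bundles}
Let $\KK\supseteq k$ be algebraically closed and let $\Lambda\subseteq
S_d\tensor\KK$ be a subspace with base scheme ${\rm Bs}(\Lambda)\subset X_\KK$.
Outside ${\rm Bs}(\Lambda)$ we have an exact sequence of vector bundles
\begin{equation}\label{syz}
0\lra \sM_\Lambda\lra \Lambda\tensor\sO\lra\sO(d)\lra 0 .
\end{equation}

\begin{lemma}\label{gg}
Let $\beta\geq 0$, and let $d$ be large in terms of $(X,H)$ and $\beta$. If
$\Lambda$ has codimension $\leq\beta$, then ${\rm Bs}(\Lambda)$ is finite of
length $\leq\beta$, and on its complement $\sM_\Lambda(\beta+1)$ is globally
generated.
\end{lemma}

\begin{proof}
A finite scheme of length $\beta+1$ imposes independent conditions on forms of
degree $d\geq\beta$. This gives the first assertion.

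Let $\sM$ be the syzygy bundle of the complete linear system. Then
$\sM=p_{2*}(\sI_{\rm diag}(d,0))$, where $\sI_{\rm diag}$ is the ideal of the
diagonal in $X\times X$. This ideal is a quotient of a sum of copies of
$\sO(-1,-1)$. By relative Serre vanishing we get a surjection
$\sO(-1)^N\to\sM$ for $d\gg 0$.

Let $\beta'$ be the codimension of $\Lambda$. Outside ${\rm Bs}(\Lambda)$ the
bundle $\sM_\Lambda$ is the kernel of a surjection $\sM\to\sO^{\beta'}$, so it
is a quotient of the kernel of the surjection $\sO(-1)^N\to\sO^{\beta'}$. By
Cramer's rule this last kernel is generated by vectors of maximal minors,
{\it i.e.}, by copies of $\sO(-\beta'-1)$.
\end{proof}

\section{Line subsheaves of Frobenius pull backs}

Let $Y$ be as in Section~2, of dimension $m\geq 2$. Put $h=H^m$, choose an
integer $\kappa\geq 0$ such that $\kappa H-K_Y$ is nef, and put
$t=\kappa+2m$.

\begin{proposition}\label{key}
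Let $\rho\geq 1$, let $a$ be an integer with $p^a>2\rho^2th$, and put
$e_0=2\rho a$. Let $V$ be a reflexive sheaf of rank $\leq\rho$ on $Y$ such that
$F^{e_0*}V$ is semistable. Suppose that $e\geq e_0$ and that
$L\subset F^{e*}V$ is an invertible subsheaf with $\deg L\geq\mu(F^{e*}V)$.
Then there is a saturated subsheaf $N\subseteq F^{e_0*}V$ such that
$$\mu(N)=\mu(F^{e_0*}V),\qquad \Delta(N)\leq 0,\qquad
L\subseteq F^{(e-e_0)*}N .$$
\end{proposition}

The point is that $e_0$ depends neither on $e$ nor on the class of $L$. For
the proof we need the following lemma. It uses the canonical filtration of
$F^*F_*$, for which see [S].

\begin{lemma}\label{nef}
Let $L$ be a line bundle on $Y$ and let $q=p^i$. Then the vector bundle
$F^{i*}\bigl((F^i_*L^{-1})^\vee\bigr)\tensor L^{-1}(qt)$ is nef.
\end{lemma}

\begin{proof}
By duality for the finite map $F^i$ we have
$(F^i_*L^{-1})^\vee\simeq F^i_*(L\tensor\omega_Y^{1-q})$. Let $I$ be the kernel
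of the multiplication map $\sO_Y\tensor_{\sO_Y^q}\sO_Y\to\sO_Y$. The $I$-adic
filtration gives a filtration of our bundle with quotients
$$(I^l/I^{l+1})\tensor\omega_Y^{1-q}(qt),\qquad 0\leq l\leq m(q-1).$$
Here $I^l/I^{l+1}$ is a locally free quotient of $S^l\Omega_Y$, and
$\Omega_Y(2)$ is globally generated. Moreover $\omega_Y^{-1}(\kappa)$ is nef
and $qt\geq 2l+(q-1)\kappa$. So all the quotients are nef, and the lemma
follows.
\end{proof}

\noindent{\it Proof of Proposition}~\ref{key}.
Write $V_j=F^{j*}V$. For $0\leq j\leq e$, put $i=e-j$ and $q=p^i$. The
inclusion of $L$ is an element of
$$H^0(F^{i*}V_j\tensor L^{-1})=H^0(V_j\tensor F^i_*L^{-1})
=\Hom\bigl((F^i_*L^{-1})^\vee,V_j\bigr).$$
Let $N_j\subseteq V_j$ be the image of this homomorphism. It is the smallest
subsheaf of $V_j$ with $L\subseteq F^{i*}N_j$. In particular
\begin{equation}\label{incl}
N_{j+a}\subseteq F^{a*}N_j\qquad\mbox{for } j+a\leq e .
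\end{equation}
Let $s_j=\rk N_j$, and consider the integers
$$\epsilon_j=\rk V\cdot\deg N_j-s_j\deg V_j .$$
For $j\leq e_0$ the sheaf $V_j$ is semistable, so $\epsilon_j\leq 0$.

\vspace{5pt}
\noindent{\bf Claim}. We have $\epsilon_j>-p^a$. If $\epsilon_j=0$ then
$\Delta(N_j)<p^{2a}$.

\vspace{5pt}
\noindent{\it Proof of the claim}. Put $s=s_j$ and
$G=F^{i*}(N_j^{\dd})\tensor L^{-1}(qt)$. Let $S\subseteq Y$ be a general
linear section of dimension $2$. Then $G|_S$ is locally free. By
Lemma~\ref{nef} it receives a map from a nef bundle which is surjective
outside a finite set. Hence $G|_S$ is nef. As $\deg L\geq q\mu(V_j)$, we get
$$0\leq\deg G\leq q\bigl(\deg N_j-s\mu(V_j)+sth\bigr).$$
Therefore $\epsilon_j\geq-\rho^2th>-p^a$.

Suppose $\epsilon_j=0$. Then $0\leq\deg G\leq qsth$. A nef bundle on a surface
satisfies $c_2\leq c_1^2$. Together with the Hodge index theorem this gives
$$q^2\Delta(N_j)=\Delta(G)\leq (s+1)\,c_1(G|_S)^2
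\leq (s+1)\frac{(\deg G)^2}{h}\leq q^2(s+1)s^2t^2h .$$
Since $(s+1)s^2t^2h<p^{2a}$, the claim is proved.

\vspace{5pt}
By (\ref{incl}), the $2\rho+1$ ranks $s_0,s_a,\ldots,s_{2\rho a}$ form a
nonincreasing sequence in $\{1,\ldots,\rho\}$. So three consecutive terms are
equal, say $s_j=s_{j+a}=s_{j+2a}$. Then (\ref{incl}) gives
$$p^a\epsilon_j\geq\epsilon_{j+a}>-p^a,\qquad
p^a\epsilon_{j+a}\geq\epsilon_{j+2a}>-p^a .$$
Hence the nonpositive integers $\epsilon_j$ and $\epsilon_{j+a}$ are zero. It
follows that $N_{j+a}$ and $F^{a*}N_j$ agree on a big open set. So
$$p^{2a}\Delta(N_j)=\Delta(N_{j+a})<p^{2a},$$
{\it i.e.}, $\Delta(N_j)\leq 0$. The sheaf $N=F^{(e_0-j)*}(N_j^{\dd})$ has the
required properties. \hfill$\Box$

\section{Maps from Frobenius pull backs of syzygy bundles}

In this section we fix integers $\rho\geq 1$ and $\beta\geq 0$, and put
$$\nu=\beta+1,\qquad h_0=H^n,\qquad e_1=32h_0\rho^2\nu^2 .$$
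We assume that $d$ is large in terms of $(X,H)$, $\rho$ and $\beta$. Let
$\KK\supseteq k$ be algebraically closed, and let $D\subset X_\KK$ be a smooth
member of $|dH|$ which \emph{contains no curve of degree $<e_1$}. We put
$h=dh_0$, which is the degree of $\sO_D(1)$. Finally $q=p^j$ is an arbitrary
power of $p$, with $j\geq 0$.

\begin{lemma}\label{van}
Let $A$ be a line bundle on $D$ which is generated by its global sections on a
big open set, and assume that $\deg A\leq\rho\nu qh$. Then
$$H^1(D,A(-l))=0\qquad\mbox{for all } l\geq qd .$$
\end{lemma}

\begin{proof}
Suppose that the vanishing holds, for all $l\geq qd$, on a smooth hyperplane
section of a smooth variety of dimension $\geq 3$. Then on that variety the
maps $H^1(A(-l-1))\to H^1(A(-l))$ are surjective for $l\geq qd$, and these
groups vanish for $l\gg 0$. So it is enough to prove the vanishing on a general
linear section $S\subseteq D$ of dimension $2$. The base locus of $A|_S$ is
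finite, so $A|_S$ is nef. Choose $\kappa\geq 0$, depending only on $(X,H)$,
such that $(d+\kappa)H-K_S$ is nef.

\vspace{5pt}
\noindent{\bf Claim}. The line bundle $P=A^{-1}(l)$ is ample on $S$.

\vspace{5pt}
\noindent{\it Proof of the claim}. On $S$ write $A\equiv\alpha H+w$ with
$w\cdot H=0$. Then $0\leq\alpha\leq\rho\nu q$, and $A^2\geq 0$ gives
$-w^2\leq\alpha^2h$. Let $C\subset S$ be an integral curve of degree
$\delta\geq e_1$, and put $C_0=C-(\delta/h)H$. By adjunction
$-C^2\leq(d+\kappa)\delta+2\leq 2d\delta$, so
$-C_0^2\leq\delta^2/h+2d\delta$. The Hodge index theorem gives
$$w\cdot C=w\cdot C_0\leq\alpha\sqrt{\delta^2+2d^2h_0\delta}
\leq\alpha\delta\Bigl(1+\frac{d}{4\rho\nu}\Bigr).$$
Therefore $A\cdot C\leq q\delta(2\rho\nu+d/4)\leq qd\delta/2$. So
$(qd/2)H-A$ is nef, which proves the claim.

\vspace{5pt}
As $\Omega_S(2)$ is globally generated, an invertible subsheaf of $\Omega_S$
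has degree at most $(d+\kappa+2)h$. On the other hand
$p\deg P\geq 2(d-\rho\nu)h$, which is larger. Hence
$H^0(\Omega_S\tensor P^{-p^i})=0$ for $i\geq 1$. Since $F_*\sO_S/\sO_S$ embeds
in $F_*\Omega_S$, the maps
$$H^1(S,P^{-p^{i}})\lra H^1(S,P^{-p^{i+1}}),\qquad i\geq 0,$$
are injective. By the claim these groups vanish for $i\gg 0$. Hence
$H^1(S,P^{-1})=0$.
\end{proof}

\begin{proposition}\label{ext}
Let $\Lambda\subseteq S_d\tensor\KK$ be a subspace of codimension $\leq\beta$.
Let $\sH$ be a reflexive sheaf on $D$ of rank $\leq\rho$ with
$\mu_{\max}(\sH)\leq 0$, and let $U\subseteq D$ be a big open set.
\begin{enumerate}
\item Every map $F^{j*}\sM_\Lambda\to\sH$ on $U\setminus{\rm Bs}(\Lambda)$
extends to a map from the trivial bundle $F^{j*}(\Lambda\tensor\sO_D)$ to
$\sH$.
\item If $u\in H^1(U,\sH(-qd))$ and $v^qu=0$ in $H^1(U,\sH)$ for all
$v\in\Lambda$, then $u=0$.
\end{enumerate}
\end{proposition}

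\begin{proof}
Removing a subset of codimension $\geq 2$ is injective on $H^1$ of a reflexive
sheaf, and bijective on $H^0$. So (2) follows from (1) by applying
$\Hom(-,\sH)$ to the sequence
\begin{equation}\label{fsyz}
0\lra F^{j*}\sM_\Lambda\lra F^{j*}(\Lambda\tensor\sO)\lra\sO(qd)\lra 0
\end{equation}
on $U\setminus{\rm Bs}(\Lambda)$. Also, in (1) we may take
$U=D\setminus{\rm Bs}(\Lambda)$.

Let $\phi$ be a nonzero map as in (1). Let $\sI\subseteq\sH$ be the reflexive
subsheaf which agrees with the image of $\phi$ on a big open set, and let
$s\leq\rho$ be its rank.

\vspace{5pt}
\noindent{\bf Claim}. $H^1(D,\sI(q\nu-qd))=0$.

\vspace{5pt}
\noindent{\it Proof of the claim}. By Lemma~\ref{gg} the sheaf $G=\sI(q\nu)$
is generated by global sections on a big open set. So are $A=\det G$ and
$G^\vee\tensor A=(\wedge^{s-1}G)^{\dd}$. As $\deg\sI\leq 0$, we have
$\deg A\leq\rho\nu qh$. Dualizing, we get an exact sequence
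$$0\lra G\lra A^{\oplus N}\lra G'\lra 0,$$
in which $G$ is a subbundle on a big open set. Since $G$ is reflexive, $G'$ is
torsion free. Now $G'\tensor A^{-1}$ is globally generated of degree
$(s-1)\deg A$. So an invertible subsheaf of $G'$ has degree at most
$s\deg A\leq\rho^2\nu qh<qdh$, and hence $H^0(G'(-qd))=0$. By
Lemma~\ref{van} we have $H^1(A(-qd))=0$. Therefore $H^1(G(-qd))=0$, as
claimed.

\vspace{5pt}
By (\ref{fsyz}), the obstruction to extending $\phi$, as a map to $\sI$, is a
class $u\in H^1(U,\sI(-qd))$, and $v^qu=0$ for all $v\in\Lambda$. Let $\bar u$
be its image in the local cohomology $H^2_{D\setminus U}(D,\sI(-qd))$ at the
finitely many base points. The scheme ${\rm Bs}(\Lambda)$ has length
$\leq\beta$, so it is cut out by forms of degree $\nu$. Choose two such forms
$g_1,g_2$ for which $U'=D\setminus\{g_1=g_2=0\}$ is big. Locally $g_i^q$ lies
in the ideal generated by the $v^q$, so $g_i^q\bar u=0$. Thus $g_i^qu$ comes
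from $H^1(D,\sI(q\nu-qd))$, and it is zero by the claim.

On $U'\subseteq U$ we have the Koszul sequence of $g_1^q,g_2^q$:
$$0\lra\sI(-qd)\lra\sI(q\nu-qd)^{\oplus 2}\lra\sI(2q\nu-qd)\lra 0 .$$
The last term has no sections, since $\mu_{\max}(\sI)\leq 0$ and $d>2\nu$.
Hence $u|_{U'}=0$. So $\phi$ extends over $U'$, and then over $D$ because
$\sH$ is reflexive. This proves the proposition.
\end{proof}

\section{Stability on almost generic hypersurfaces}

\begin{notation}\label{n2}
Let $k\subseteq k'\subseteq\KK$ be algebraically closed fields. For
$f\in S_d\tensor\KK$, let $k'(f)$ be the field generated over $k'$ by the
coordinates of $f$. We call $f$ \emph{$\beta$-generic over $k'$} if its divisor
$D\subset X_\KK$ is smooth and
$${\rm tr.deg}_{k'}\,k'(f)\geq\dim S_d-\beta .$$
If $k'$ is replaced by an algebraically closed extension of transcendence
degree $\leq\beta'$ inside $\KK$, then $f$ is $(\beta+\beta')$-generic over the
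new field.

Throughout this section $f$ is $\beta$-generic over $k'$, and $W$ is a strongly
semistable reflexive sheaf of rank $\leq\rho$ on $X_{k'}$. We assume that $d$
is large in terms of $(X,H)$, $\rho$ and $\beta$ only.
\end{notation}

A curve imposes at least $d+1$ conditions on $S_d$. This has two consequences.
Firstly, $D$ contains no positive dimensional subvariety defined over $k'$, so
a big open subset of $X_{k'}$ meets $D$ in a big open subset of $D$. Secondly,
integral curves of degree less than a given $e_1$ form a bounded family, so
the forms which vanish on one of them lie in a closed subset of $S_d$ whose
codimension tends to infinity with $d$. Hence the results of Section~4 apply
to $D$, for sheaves of rank $\leq\rho^2$.

\begin{lemma}\label{rigid}
Let $0\neq M\subsetneq W_D$ be a saturated subsheaf with quotient $Q$, and put
$\sH=\sHom(M,Q^{\dd})$. Assume that $\mu_{\max}(\sH)\leq 0$ and
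$H^0(D,\sH)=0$. Then $W_\KK$ has a subsheaf $\tilde M$ with
$\rk\tilde M=\rk M$ and $d\,\mu(\tilde M)=\mu(M)$.
\end{lemma}

\begin{proof}
The Quot scheme of $W_D$ is defined over $k'(f)$, and its tangent space at $Q$
is $\Hom(M,Q)=0$. So $M$ is defined over a finite separable extension $K$ of
$k'(f)$. Choose a smooth affine $k'$-variety $T$ with function field $K$, such
that $f$ gives an unramified map $\tau\mapsto f_\tau$ from $T$ to
$S_d\tensor k'$, with all the divisors of the $f_\tau$ smooth. The image of
its differential at the generic point spans a subspace
$\Lambda\subseteq S_d\tensor\KK$ of codimension $\leq\beta$.

Consider the smooth irreducible variety
$\{(x,\tau)\in X_{k'}\times T\mid f_\tau(x)=0\}$, whose geometric generic
fibre over $T$ is $D$. Along $D\setminus{\rm Bs}(\Lambda)$ it is smooth over
$X_{k'}$, with relative tangent bundle $\sM_\Lambda$. So it has an open subset
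$Y$, meeting $D$ in a big open set, such that $Y\to X_{k'}$ is smooth, $W$ is
locally free on the image, and $M$ extends to a subbundle of the pull back of
$W$ to $Y$. This subbundle gives a morphism $\gamma:Y\to{\rm Gr}(W)$ over
$X_{k'}$, where ${\rm Gr}(W)$ is the Grassmannian of locally free quotients of
$W$ of rank $\rk Q$.

\vspace{5pt}
\noindent{\bf Claim}. The map $\gamma$ is constant on the connected components
of the closed fibres of $Y\to X_{k'}$.

\vspace{5pt}
\noindent{\it Proof of the claim}. Let $Y\to Y^{(j)}$ be the $j$-th relative
Frobenius morphism over $X_{k'}$. Suppose that $\gamma$ factors through a map
$\gamma_j$ on $Y^{(j)}$, as it does for $j=0$. The relative differential of
$\gamma_j$, pulled back to $Y$ and then to $D$, is a map
$F^{j*}\sM_\Lambda\to\sH$ on a big open set. By Proposition~\ref{ext}(1) it
extends to a trivial bundle, so it is zero as $H^0(\sH)=0$. Hence the relative
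differential of $\gamma_j$ vanishes, and $\gamma_j$ factors through
$Y^{(j+1)}$. Thus on each closed fibre $\gamma$ factors through all powers of
Frobenius. This proves the claim.

\vspace{5pt}
Let $\Gamma$ be the normalization of the closure of $\gamma(Y)$. By the claim,
the projective map $\pi:\Gamma\to X_{k'}$ is generically finite. The map
$\gamma$ lifts to $\Gamma$, and we show that $\pi$ is \'etale along the image
of $Y$. Let $z\in Y$ be a closed point over $x\in X_{k'}$. As $Y\to X_{k'}$ is
smooth, it has a formal section through $z$. This gives a retraction of
$\widehat\sO_{X,x}\to\widehat\sO_{\Gamma,\gamma(z)}$. Both rings are domains of
dimension $n$, so the retraction is an isomorphism.

Now extend scalars to $\KK$. Let $l_1,\ldots,l_n$ be general linear forms. The
curve $C=D\cap\{l_1=\cdots=l_{n-2}=0\}$ lies in the big open subset of $D$
given by $Y$. So $\gamma$ gives a section of $\pi$ over $C$, along which $\pi$
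is \'etale. Its image is therefore open and closed in $\pi^{-1}(C)$. But
$\pi^{-1}(C)$ is, as a set, the inverse image of a line under the surjective
map
$$(f:l_1^d:\cdots:l_n^d)\circ\pi:\Gamma_\KK\lra\bP^n_\KK ,$$
so it is connected by Bertini's theorem ([FL], Theorem~2.1). Hence $\pi$ is an
isomorphism over a neighbourhood of $C$. The tautological subbundle thus
defines a saturated subsheaf $\tilde M\subset W_\KK$ with
$\tilde M|_C=M|_C$. Comparing degrees on $C$ proves the lemma.
\end{proof}

\begin{proposition}\label{ss}
The sheaf $W_D$ is strongly semistable.
\end{proposition}

\begin{proof}
Suppose not. By (A), after replacing $W$ by a Frobenius pull back, $W_D$ is not
semistable and its Harder--Narasimhan factors are strongly semistable. Let $M$
be the first of them. By (B), the sheaf $\sH$ of Lemma~\ref{rigid} has
$\mu_{\max}(\sH)<0$. That lemma then gives a subsheaf of $W_\KK$ of slope
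$>\mu(W)$, which is a contradiction.
\end{proof}

\begin{lemma}\label{hom}
Let $W'$ be another strongly semistable reflexive sheaf of rank $\leq\rho$ on
$X_{k'}$, with $\mu(W')=\mu(W)$. Then the restriction map
$$\Hom(W',W)\tensor_{k'}\KK\lra\Hom(W'_D,W_D)$$
is surjective.
\end{lemma}

\begin{proof}
Put $\sW=\sHom(W',W)$. By Proposition~\ref{ss} and (B), the sheaf
$\sW_D=\sHom(W'_D,W_D)$ is semistable of degree $0$. Let $X^\circ\subseteq
X_{k'}$ be the open set where $W$ and $W'$ are locally free. Its complement has
codimension $\geq 3$. For $i\geq 1$ let $U_i\subset X^\circ_\KK$ be the
subscheme $\{f^i=0\}$, and put $U=U_1$. We have to lift the sections of $\sW$
on $U$ to $X^\circ_\KK$.

We first note that $H^1(X^\circ,\sW(-l))=0$ for $l\gg 0$. Indeed, the reflexive
sheaf $\sW$ is the kernel of a map $P_0\to P_1$ between direct sums of line
bundles. For $l\gg 0$ we have $H^0(X^\circ,P_1(-l))=0$ and
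$H^1(X^\circ,P_0(-l))=H^1(X_{k'},P_0(-l))=0$. Hence all sections of $\sW$ on
$U_i$ lift to $X^\circ_\KK$ when $i\gg 0$, and it is enough to prove the
following

\vspace{5pt}
\noindent{\bf Claim}. For all $i\geq 1$, the map
$H^0(U_{i+1},\sW)\to H^0(U_i,\sW)$ is surjective.

\vspace{5pt}
\noindent{\it Proof of the claim}. We use induction on $i$. Put $K=k'(f)$. As
$\partial$ runs over the derivations of $K$ over $k'$, the forms $\partial f$
span a subspace $\Lambda\subseteq S_d\tensor\KK$ of codimension $\leq\beta$.

Write $i=ql$, where $q$ is a power of $p$ and $p\nmid l$, and put $g=f^q$. The
scheme $U_i=\{g^l=0\}$ is defined over $K^q$. So it is enough to lift a section
$\sigma$ which is defined over $K^q$. Cover $X^\circ$ by affine open sets
$X_\alpha$, and lift $\sigma$ to
$\sigma_\alpha\in H^0(X_\alpha,\sW)\tensor_{k'}K^q$. Then
\begin{equation}\label{coc}
\sigma_\alpha-\sigma_{\alpha'}=g^l\,u_{\alpha\alpha'} .
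\end{equation}
The class $u\in H^1(U,\sW(-id))$ of the cocycle $(u_{\alpha\alpha'})$ is the
obstruction to lifting $\sigma$ to $U_{i+1}$.

A derivation $\partial$ of $K$ gives the derivation
$\partial_q:x^q\mapsto(\partial x)^q$ of $K^q$, and $\partial_qg=v^q$, where
$v=\partial f$. Applying $\partial_q$ to (\ref{coc}) we get
$$\partial_q\sigma_\alpha-\partial_q\sigma_{\alpha'}
=g^{l-1}\bigl(l\,v^qu_{\alpha\alpha'}+g\,\partial_qu_{\alpha\alpha'}\bigr).$$
If $l=1$ this says that $v^qu=0$. If $l>1$ it says that the
$\partial_q\sigma_\alpha$ define a section on $U_{i-q}$, and that $l\,v^qu$ is
the obstruction to lifting this section to $U_{i-q+1}$. So again $v^qu=0$, by
the induction hypothesis.

Thus $v^qu=0$ for all $v\in\Lambda$. Proposition~\ref{ext}(2), applied to
$\sH=\sW_D((q-i)d)$, gives $u=0$. This proves the claim and the lemma.
\end{proof}

\begin{lemma}\label{st}
If $W$ is stable then $W_D$ is stable.
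\end{lemma}

\begin{proof}
Otherwise $W_D$ has a proper saturated stable subsheaf $G$ of the same slope.
Let $M$ be the largest saturated subsheaf of $W_D$ of this slope all of whose
Jordan--H\"older factors have reflexive hull isomorphic to $G$.

If $M=W_D$, there is a nonzero map $W_D\to G\subset W_D$. This endomorphism is
not a scalar, which contradicts Lemma~\ref{hom}. So $Q=W_D/M$ is nonzero, and
$\Hom(M,Q^{\dd})=0$ by the maximality of $M$. By Proposition~\ref{ss}, the
sheaves $M$ and $Q$ are strongly semistable of the same slope. Hence
$\sHom(M,Q^{\dd})$ is semistable of degree $0$. Now Lemma~\ref{rigid}
contradicts the stability of $W$.
\end{proof}

When $n=3$ the surface $D$ may pass through singular points of $W$, and then
$\Delta(W_D)<d\,\Delta(W)$. The next lemma bounds this loss.

\begin{lemma}\label{disc}
We have $\Delta(W_D)\geq\Delta(W)$.
\end{lemma}

\begin{proof}
Recall that $\Delta(W)\geq 0$. If $n\geq 4$, then $D$ contains no positive
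dimensional component of the singular set of $W$. So $W|_D$ is locally free in
codimension $2$, and $\Delta(W_D)=d\,\Delta(W)$.

Let $n=3$ and $s=\rk W$. The sheaf $\sE=\sExt^1(W,\sO_X)$ has finite length.
For a point $x$ of its support and a form $g$, put
$\lambda_x(g)=\length(\sE_x/g\sE_x)$. As $W$ has projective dimension
$\leq 1$, we have $\sExt^1_D(W|_D,\sO_D)=\sE|_D$. By local duality this sheaf
has the same length as $W_D/(W|_D)$. Therefore
\begin{equation}\label{loss}
\Delta(W_D)=d\,\Delta(W)-2s\sum_x\lambda_x(f),
\end{equation}
and the corresponding formula holds for every smooth hypersurface.

Fix $d_1\geq 2$ such that Proposition~\ref{ss} holds in degree $d_1$ for
$\beta=1$. The generic form of degree $d_1$ vanishing at $x$ is $1$-generic. We
apply (C) and (\ref{loss}) to it and then specialize. This gives a nonzero
form $g$ of degree $d_1$ over $k'$ with
$$g(x)=0,\qquad 2s\lambda_x(g)\leq d_1\Delta(W).$$

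The forms $f'$ of degree $d$ with $\lambda_x(f')\geq\lambda_x(f)$ make up a
closed cone defined over $k'$. It contains $f$, so it has codimension
$\leq\beta$. Hence it contains a nonzero element of the $(\beta+1)$-dimensional
space spanned by the forms $g^il^{d-id_1}$, $0\leq i\leq\beta$, where $l$ is a
linear form with $l(x)\neq 0$. Near $x$ such an element is a unit times $g^i$
for some $i\leq\beta$. Therefore $\lambda_x(f)\leq\beta\lambda_x(g)$.

Finally, $D$ passes through at most $\beta$ points defined over $k'$. So
(\ref{loss}) gives $\Delta(W_D)\geq(d-\beta^2d_1)\Delta(W)\geq\Delta(W)$.
\end{proof}

\begin{proposition}\label{sub}
Let $N\subseteq W_D$ be a nonzero saturated subsheaf with $\mu(N)=\mu(W_D)$.
Then $N=\tilde N_D$ for a saturated subsheaf $\tilde N\subseteq W_\KK$ with
$\mu(\tilde N)=\mu(W)$, and $\Delta(\tilde N)\leq\Delta(N)$.
\end{proposition}

\begin{proof}
We take $d$ so large that the preceding results hold with $\beta+\rho^2$ in
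place of $\beta$. The Jordan--H\"older factors of $W$ are strongly semistable.
So by Lemma~\ref{st} a Jordan--H\"older filtration of $W$ induces one of
$W_D$. Hence $N$ contains a subsheaf isomorphic to $G_D$, where $G$ is the
reflexive hull of a Jordan--H\"older factor of $W$.

By Lemma~\ref{hom}, the inclusion $G_D\subseteq W_D$ extends to a map
$G_\KK\to W_\KK$. This map is injective with saturated image. As
$\dim\Hom(G,W)\leq\rho$, it is defined over an algebraically closed extension
of $k'$ of transcendence degree $\leq\rho$. We replace $k'$ by this extension,
$W$ by $(W/G)^{\dd}$, and $N$ by the saturation of its image, and repeat.

After at most $\rho$ steps we obtain $\tilde N$. It is strongly semistable and
is defined over an extension of $k'$ of transcendence degree $\leq\rho^2$. So
Lemma~\ref{disc} applies to $\tilde N$, and gives the last assertion.
\end{proof}

\section{Main results}

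\begin{notation}\label{n3}
Fix $r$ and $d$, and put $\rho=2^r$. The numbers $h$ and $\kappa$ of Section~3
can be taken to be the same for all smooth $D\in|dH|$, over all algebraically
closed extensions of $k$. Let $e_0$ be the corresponding integer of
Proposition~\ref{key}. For a reflexive sheaf $E$ of rank $r$ put
$$W^s=(\wedge^sF^{e_0*}E)^{\dd},\qquad 0<s<r .$$
We say that a smooth $D\in|dH|$ is \emph{adapted} to $E$ if, for each $s$,
\begin{enumerate}
\item the sheaf $W^s_D$ is semistable, and
\item for every nonzero saturated $N\subseteq W^s_D$ with $\mu(N)=\mu(W^s_D)$
and $\Delta(N)\leq 0$, there is a saturated $\tilde N\subseteq W^s$ with
$\mu(\tilde N)=\mu(W^s)$ and $\Delta(\tilde N)\leq 0$, such that $\tilde N|_D$
and $N$ agree at the generic point of $D$.
\end{enumerate}
In (2) we then have $\tilde N_D=N$, as both are saturated in $W^s_D$.
\end{notation}

\begin{remark}\label{constr}
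In a family of pairs $(E,D)$ over a base of finite type, being adapted is a
constructible condition on the geometric fibres. Indeed, after stratifying the
base, the sheaves $W^s$ and $W^s_D$ are the fibres of flat families. By
Grothendieck's lemma ([HL], Lemma~1.7.9), their saturated subsheaves of at
least the same slope are parametrized by subschemes of finite type of the
relative Quot schemes. On these, the conditions on slopes and discriminants,
and agreement at the generic point of $D$, are constructible. So the assertion
follows from Chevalley's theorem.
\end{remark}

\begin{proposition}\label{adapt}
Assume that $d$ is large enough for {\rm (F)} to hold on $X$, and let $D$ be
adapted to $E$. If $E$ is strongly semistable (strongly stable), then so is
$E|_D$.
\end{proposition}

\begin{proof}
Let $E$ be strongly semistable. Let $M\subset F^{e*}E_D$ be a saturated
subsheaf of rank $s$, where $0<s<r$, with $\mu(M)\geq\mu(F^{e*}E_D)$. Pulling
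back further, we may assume $e\geq e_0$. Put $V=(\wedge^sE_D)^{\dd}$ and
$L=\det M\subset F^{e*}V$. Since $F^{e_0*}V=W^s_D$, Proposition~\ref{key}
applies and gives a subsheaf $N\subseteq W^s_D$. Let $\tilde N$ be as in
Notation~\ref{n3}, and put
$$N'=F^{(e-e_0)*}\tilde N\subseteq(\wedge^sF^{e*}E)^{\dd}.$$
Then $L\subseteq N'_D$. By (B), $N'$ is strongly semistable of slope
$s\mu(F^{e*}E)$, and $\Delta(N')\leq 0$. By Lemma~\ref{flat}(1), the sheaf
$N'_D$ is semistable. Hence $\deg L=\mu(N'_D)$, {\it i.e.},
$\mu(M)=\mu(F^{e*}E_D)$. This proves that $E|_D$ is strongly semistable.

It remains to show that the existence of $M$ forces $F^{e*}E$ to be
nonstable.

\vspace{5pt}
\noindent{\bf Claim}. There is an invertible saturated subsheaf
$\tilde L\subseteq N'$ of degree $\mu(N')$ whose restriction agrees with $L$
at the generic point of $D$.

\vspace{5pt}
\noindent{\it Proof of the claim}. The algebra $\sA=\sEnd(N')$ is numerically
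flat, and $\sA|_D=\sEnd(N'_D)$. The right ideal $\sHom(N'_D,L)$ of $\sA|_D$ is
reflexive of degree $0$. By Lemma~\ref{flat}(2) and (F), it is the restriction
of a numerically flat subbundle $\sJ\subseteq\sA$. The multiplication map
$\sJ\tensor\sA\to\sA/\sJ$ vanishes along $D$, so it is zero. Thus $\sJ$ is a
saturated right ideal of rank $\rk N'$, and hence $\sJ=\sHom(N',\tilde L)$ for
a saturated subsheaf $\tilde L$ of rank one. As $\deg\sJ=0$, the claim follows.

\vspace{5pt}
Evaluating the Pl\"ucker quadrics on $\tilde L$ gives a map
$$\tilde L^{\tensor 2}\lra
(\wedge^{s-1}F^{e*}E\tensor\wedge^{s+1}F^{e*}E)^{\dd}$$
of semistable sheaves of the same slope. It vanishes along $D$, because
$L=\det M$. So it is zero. Hence $\tilde L=\det\tilde M$ for a saturated
subsheaf $\tilde M\subset F^{e*}E$ of rank $s$, and
$\mu(\tilde M)=\mu(F^{e*}E)$. So $F^{e*}E$ is not stable, which proves the
proposition.
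\end{proof}

\noindent{\it Proof of Theorem}~\ref{main}.
Choose $d_0$ such that, for $d\geq d_0$, the statement (F) holds on $X$ and the
results of Section~5 hold with $\rho=2^r$ and $\beta=b+c$. The integer $e_0$
depends on $d$, but this causes no circularity, since the bounds of Section~5
depend on a sheaf only through its rank.

By Remark~\ref{constr}, the pairs $(y,D)$ with $D$ smooth and not adapted to
$E_y$ form a constructible subset of $B\times|dH|$. Write it as a finite union
of irreducible locally closed sets. Let $\Sigma_1,\ldots,\Sigma_m$ be those
among them which contain a closed point $(y,D)$ with $E_y$ strongly
semistable, and let $Z_i$ be the closure of the image of $\Sigma_i$ in $|dH|$.

\vspace{5pt}
\noindent{\bf Claim}. Each $Z_i$ has codimension $>c$.

\vspace{5pt}
\noindent{\it Proof of the claim}. Suppose that $Z_i$ has codimension $\leq c$.
Let $(y,f)$ be a geometric generic point of the inverse image of $\Sigma_i$ in
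$B\times(S_d\setminus 0)$, with values in a field $\KK$. Let $k'$ be the
algebraic closure of $k(y)$ in $\KK$. Then $f$ is $c$-generic over $k$, and so
it is $(b+c)$-generic over $k'$. For each $e$ the semistability of
$F^{e*}E_y$ is an open condition on $\Sigma_i$, and it holds at some point.
Hence the sheaf $E_y$ on $X_{k'}$ is strongly semistable, and by (B) so are the
associated sheaves $W^s$. By Propositions~\ref{ss} and \ref{sub}, the divisor
of $f$ is adapted to $E_y$. This contradicts the definition of $\Sigma_i$ and
proves the claim.

\vspace{5pt}
Put $Z=Z_1\cup\cdots\cup Z_m$. If $D\notin Z$ is smooth and $E_y$ is strongly
semistable, then $D$ is adapted to $E_y$. Now Proposition~\ref{adapt} proves
the theorem. \hfill$\Box$

\begin{cor}\label{c1}
Let $r\geq 1$.
\begin{enumerate}
\item There is $d_0(X,H,r)$ with the following property. For $d\geq d_0$ and
every strongly semistable torsion free sheaf $E$ of rank $r$, the sheaf $E|_D$
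is strongly semistable for all $D$ in a dense open subset of $|dH|$.
\item For every $\delta$ there is $d_0(X,H,r,\delta)$ with the following
property. For $d\geq d_0$ there is a dense open set $U\subseteq|dH|$ such that
$E|_D$ is strongly semistable for all $D\in U$ and all strongly semistable
reflexive sheaves $E$ of rank $r$ with $\Delta(E)\leq\delta$.
\end{enumerate}
Both statements also hold for strong stability.
\end{cor}

\begin{proof}
(1) For general $D$, the sheaf $E|_D$ is torsion free and agrees with
$E^{\dd}|_D$ on a big open set. Apply Theorem~\ref{main} to $E^{\dd}$ with
$b=c=0$.

(2) After tensoring with a line bundle, we may assume that $c_1(E)$ lies in a
fixed finite set of numerical classes. By (D) these sheaves occur in a flat
family of reflexive sheaves over some $B$ of finite type. Apply
Theorem~\ref{main} with $b=\dim B$ and $c=0$.
\end{proof}

\begin{cor}\label{c2}
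Let $E$ be a torsion free sheaf of rank $r$ on $X$.
\begin{enumerate}
\item Let $d$ be large in terms of $(X,H)$ and $r$. Then there is a dense open
set of hypersurfaces $D\in|dH|$ such that, for all $e\gg 0$, the
Harder--Narasimhan filtration of $F^{e*}E$ restricts to that of
$F^{e*}E|_D$.
\item If $E$ is strongly semistable (strongly stable), then so is its
restriction to some smooth complete intersection surface in $X$ defined over
$k$. In particular this holds for $k=\overline{\mathbb F}_p$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Corollary~\ref{c1}(1) to the finitely many strongly semistable
factors given by (A). For (2), apply it $n-2$ times.
\end{proof}

\begin{remark}\label{r1}
Theorem~\ref{main} does not hold for all smooth hypersurfaces, in any
dimension. The following example is modelled on [Br]. Let $q=p^e>n$, and let
$D\subset\bP^n_k$ be the smooth hypersurface $\sum x_i^{q+1}=0$. On $D$ the
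vector $(x_0,\ldots,x_n)$ is a syzygy of $(x_0^q,\ldots,x_n^q)$. So it gives a
nonzero map
$$\sO_D(-1)\lra F^{e*}(\Omega_{\bP^n_k}(1))|_D .$$
The target has slope $(q/n)\deg\sO_D(-1)<\deg\sO_D(-1)$. Thus the strongly
semistable bundle $\Omega_{\bP^n_k}$ is not strongly semistable on $D$.
\end{remark}

\begin{remark}\label{r2}
The hypothesis $\dim D\geq 2$ is used both in Section~3 and in Section~4. On a
curve there is no discriminant, and Proposition~\ref{key} has no analogue. So
the following question is not answered here. Let $E$ be strongly semistable on
a smooth projective surface over $\overline{\mathbb F}_p$. Is there a smooth
curve in some $|dH|$, defined over $\overline{\mathbb F}_p$, on which $E$ is
strongly semistable?
\end{remark}

\end{document}
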